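# Semistable Reduction and Arithmetic $\mathcal D$-modules on $F$-finite Schemes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that an overconvergent $F$-isocrystal on any $F$-finite noetherian scheme is potentially semistable. For $k[[x_1,\dots,x_n]]$ this is the $p$-adic local monodromy theorem in dimension $n$. We deduce that on a regular scheme of finite type over such a ring, an $F$-isocrystal overconvergent along an arbitrary divisor is a coherent $\mathcal D^\dagger$-module; this answers a question of Caro. We also prove the finiteness of de Rham cohomology over Robba rings of any dimension. Valuations with defect are handled by a new argument, which untilts them to characteristic zero.

## Introduction

This paper concerns the local theory of $p$-adic coefficients in arbitrary dimension. Let $k$ be a perfect field of characteristic $p$. In dimension one the theory rests on three facts about a module with connection and Frobenius structure over the bounded Robba ring of $k((x))$. It is quasi-unipotent, as conjectured by Crew and proved in [An], [K0], [Me]. It is coherent over the ring $D^\dagger$ of $\operatorname{Spf}W(k)[[x]]$ [C2]. Its de Rham cohomology over the Robba ring has finite dimension [C1]. In [C3] Crew constructed $D^\dagger$ for formal schemes such as $\operatorname{Spf}W(k)[[x_1,\dots,x_n]]$, as a foundation for a corresponding theory in higher dimension.

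We prove all three statements for every $n$. Let $f\in k[[x_1,\dots,x_n]]$ be any nonzero power series and $E$ an $F$-isocrystal overconvergent along $f=0$.

1. On a suitable regular projective alteration, $E$ has a logarithmic extension with nilpotent residues (theorem 3.2.2).
2. $E$ is a coherent module over Crew's ring $D^\dagger$ (theorem 4.4.2).
3. The de Rham cohomology of $E$ over the ring of germs, as $\lambda\to1$, of functions on $\{|x_1|,\dots,|x_n|<1,\ |f|\ge\lambda\}$ has finite dimension (theorem 4.5.1).

The first statement is proved for every $F$-finite noetherian scheme, with a covering for Gabber's alteration topology in place of a single alteration. The second is proved for every regular scheme of finite type over $k[[x_1,\dots,x_n]]$. The last two are $p$-adic counterparts of Gabber's finiteness theorem in étale cohomology [ILO].

For varieties, semistable reduction is Shiho's conjecture, proved by Kedlaya [K1] (see also [K5]). Coherence is due in that case to Berthelot [B2] for the constant coefficient and to Caro and Tsuzuki [CT] in general. Y. Liu [L1], [L2] recently extended both theorems to schemes of finite type over $k[[t]]$, and Du [Du] proved semistable reduction for modules defined only near a divisor of a smooth variety. Over a base of higher dimension, Caro [Ca, Introduction] records that coherence is unknown even for the constant coefficient.

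The hardest case of Kedlaya's theorem is that of a valuation with transcendence defect. In [K1, IV] and [Du] it is treated by constructing Artin–Schreier covers along a fibration in curves. Our method, the subject of §2, is different. In characteristic zero a connection at a point of type 4 is étale locally trivial, so a point with defect can be joined to a point without defect by a chain of disks on which the connection is trivial. We apply this to a single untilt of the valued field. We then show that the Frobenius structure spreads triviality along a disk from that one untilt to the whole Robba ring (proposition 2.2.1). The argument needs the isocrystal only on a formal neighborhood of a point.

In §1 we set up isocrystals on $F$-finite schemes and adapt the extension criterion of [K1, I] and [Sh]. In §3 we pass from the local theorem to all valuations, following the plan of [K1, II]. In §4 we prove the finiteness theorems, by a dévissage modeled on [B2] together with a compactness argument. Theorem 4.4.2 is not proved for all the formal schemes of [C3], since it uses a projective alteration, and we do not discuss general holonomic modules.

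*Notation and Conventions.* Schemes of characteristic $p$ are separated, noetherian and $F$-finite, hence excellent [Ku]. The *$p$-rank* of an integral scheme with function field $K$ is $\dim_K\Omega^1_K$. It is unchanged by finite extension of $K$, and drops on passing to a proper closed subscheme [Ku].

We write $M_{\mathbb Q}=M\otimes\mathbb Q$ and $\partial^{[I]}=\partial^I/I!$. An element and a chosen lifting are denoted by the same letter. A region defined by strict inequalities is the union of the corresponding rational subsets.

We use unramified coefficients and the $p$th power Frobenius. The general case reduces to this one by restricting scalars and taking the direct sum of finitely many Frobenius pullbacks.

## 1. Isocrystals

### 1.1 Charts.

A *chart* is a regular noetherian domain $A$ of characteristic $p$ with a finite $p$-basis $x_1,\dots,x_n$, whose members we call coordinates. On a regular $F$-finite scheme, functions whose differentials are a basis of $\Omega^1$ form a $p$-basis. Near any point one may take a regular system of parameters together with liftings of a $p$-basis of the residue field.

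A chart has a $p$-adically complete flat lifting $\mathcal A$, formally étale over $\mathbb Z_p[x]$ [BM, §1]. Homomorphisms of charts therefore lift, and the images of the coordinates may be lifted at will. In particular $\mathcal A$ has a Frobenius $\varphi$ with $\varphi(x_i)=x_i^p$, and it has operators $\partial^{[I]}$. If $\sigma$ is a homomorphism from $\mathcal A$ to a ring complete along an ideal $J\ni p$, the homomorphisms congruent to $\sigma$ modulo $J$ are the
$$\sigma_\xi(a)=\sum_I\sigma(\partial^{[I]}a)\,\xi^I,\qquad \xi\in J^{\oplus n}.$$

For $0\ne f\in A$ let $\hat{\mathcal A}_f$ be the $p$-adic completion of $\mathcal A[1/f]$, and put
$$\mathcal A_f^{(m)}=\Big\{\sum_{i\ge0} p^ia_if^{-mi}: a_i\in\mathcal A\Big\}=\{a\in\hat{\mathcal A}_f: f^{mi}a\in\mathcal A+p^{i+1}\hat{\mathcal A}_f\text{ for all }i\}.$$
The ring $\mathcal A^\dagger_f=\bigcup_m\mathcal A^{(m)}_{f,\mathbb Q}$ is also the union of the rings of functions on the affinoids $X_\lambda=\{|f|\ge\lambda\}\subset\operatorname{Spa}\mathcal A_{\mathbb Q}$, for $|p|<\lambda<1$ (cf. [B1, §4]). The second description of $\mathcal A^{(m)}_f$ gives
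$$\mathcal A_f^{(m)}\cap p^j\hat{\mathcal A}_f=(p/f^m)^j\mathcal A_f^{(m)},\tag{1.1.1}$$
and, if $t\neq 0$ and $f$ is not a zero divisor in $A/tA$,
$$\mathcal A_{tf}^{(m)}[1/t]\cap\hat{\mathcal A}_f=\mathcal A_f^{(m)}.\tag{1.1.2}$$

### 1.2 Overconvergent $F$-isocrystals.

**1.2.1 Definition.** *An* overconvergent $F$-isocrystal *on $(A,f)$ is a finite projective $\mathcal A^\dagger_f$-module $E$ with an integrable connection and a horizontal isomorphism $\varphi^*E\simeq E$.*

We will just say "isocrystal." The union of the $\mathcal A^\dagger_f$ over all $f$ is a field, so $E$ becomes free when $f$ is replaced by a suitable multiple.

**1.2.2 Lemma.** *There are $\lambda_0<1$ and $c\ge2$, with $\lambda_0^c>|p|^{1/(p-1)}$, having the following properties. The module $E$ and its connection are defined on $X_{\lambda_0}$, and its Frobenius structure on $X_{\lambda_0^{1/p}}$. For $\lambda_0\le\lambda<1$ the Taylor series $\sum\partial^{[I]}(v)\xi^I$ converge on $X_\lambda\times\{|\xi|\le\lambda^c\}$.*

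*Proof.* This is Dwork's argument. The data are defined on some $X_\lambda$, where the $\partial_i$ are bounded, so the series converge for $|\xi|\le\epsilon$ with some $\epsilon<\lambda$. Since $|(x+\xi)^p-x^p|\le\max(|\xi|^p,|p\xi|)$, pulling back by $\varphi$ replaces $(\lambda,\epsilon)$ by $(\lambda^{1/p},\min(\epsilon^{1/p},\epsilon/|p|))$. After finitely many steps the minimum is always $\epsilon^{1/p}$. Starting from that stage, take $c=p\log\epsilon/\log\lambda$ and then $\lambda_0$ close to $1$. ∎

So if $\sigma$ is a map from an analytic space to $X_{\lambda_0}$ and $|\xi|<|\sigma^*f|^c$ everywhere, the Taylor series gives a horizontal isomorphism
$$\sigma_\xi^*E\simeq\sigma^*E.\tag{1.2.2.1}$$
For a homomorphism of charts $\psi:A\to A'$ with $\psi(f)\ne0$, it follows that $\psi^*E$ is an isocrystal on $(A',\psi(f))$, independent of the lifting of $\psi$. It satisfies the lemma *with the same $\lambda_0$ and $c$*.

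Let $U$ be open in a scheme $X$. An isocrystal on $(U,X)$ is a family of isocrystals, compatible with pullback, on all pairs $(A,f)$ with a morphism $\operatorname{Spec}A\to X$ sending $D(f)$ into $U$. An overconvergent $F$-isocrystal in Berthelot's sense gives such a family.

**1.2.3 Traits.** A *trait* is a homomorphism $\gamma:A\to\ell[[\tau]]$, with $\ell$ algebraically closed and $\gamma(f)\ne0$. We write $E_\gamma$ for the extension of $\gamma^*E$ to the Robba ring over $W(\ell)_{\mathbb Q}$. We say that $E$ is *unipotent* at $\gamma$ if $E_\gamma$ is a successive extension of trivial connections. It is *tame* at $\gamma$ if $E_\gamma$ has intrinsic generic radius of convergence $1$ near the boundary.

By the theory of exponents of Christol and Mebkhout, tameness is equivalent to unipotence after a substitution $\tau\mapsto\tau^N$ with $p\nmid N$ [K3, 13.6.2]. Because of the Frobenius structure, both properties are unaffected by replacing $\ell[[\tau]]$ with $\ell[[\tau^{1/p}]]$. From (1.2.2.1) we get:

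**1.2.4 Lemma.** *If $\gamma\equiv\gamma'\bmod\tau^N$ with $N>c\operatorname{ord}\gamma(f)$, then $E_\gamma\simeq E_{\gamma'}$. In particular $E_\gamma$ is trivial if $\gamma(f)$ is a unit.* ∎

### 1.3 Logarithmic extensions.

Suppose $f=t_1\cdots t_r\,g$, where the $t_i$ are distinct coordinates generating prime ideals and $g$ is a product of other coordinates. Put $\theta_i=t_i\partial/\partial t_i$. A trait is *standard along $t_i$* if it sends $t_i$ to $\tau$ and the other coordinates into $\ell$, and if $\gamma^{-1}(\tau\ell[[\tau]])=t_iA$. Expansion in powers of $t_i$ gives such a trait, and it is unique up to extension of $\ell$.

**1.3.1 Proposition.** *If $E$ is unipotent at the standard traits along $t_1,\dots,t_r$, it extends to a finite projective $\mathcal A_g^\dagger$-module $V$ with Frobenius structure, whose connection has logarithmic poles and nilpotent residues along the $t_i$.*

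*Proof.* We treat the $t_i$ in turn. Let $t$ be one of them, $\theta=t\partial_t$, and let $M$ be the extension constructed so far. It is a module over $\mathcal A^\dagger_{th}$, with $h$ a product of other coordinates. Put $\mathcal B=\mathcal A/t\mathcal A$ and $e=\operatorname{rk}E$.

The region $|t|<1$ is the product of $\operatorname{Spa}\mathcal B_{\mathbb Q}$ with an open disk. The standard trait lifts to $\mathcal A\to\mathcal B[[t]]\to W(\ell)[[t]]$, and $\hat{\mathcal B}_h\to W(\ell)$ is isometric. By hypothesis, on an annulus $\alpha_0\le|t|<1$ over $L=W(\ell)_{\mathbb Q}$ we have $M=M_L\otimes_L\mathcal O$, with $M_L=\ker\theta^e$. Fix $\alpha_0<\alpha<\alpha^{1/p}<\beta<1$, and let $S_\mu$ be the ring of functions on $\{\alpha\le|t|\le\beta,\ |h|\ge\mu\}$.

Put
$$Q_l=\prod_{j=1}^l(1-\theta^2/j^2),\qquad P_l=1-(1-Q_l^e)^e.$$
Then $P_l\equiv1\bmod\theta^e$, and $P_l$ vanishes to order $e$ at the integers $j$ with $0<|j|\le l$. It is integer-valued of degree $O(l)$, so its first $e$ Taylor coefficients at integers are $p$-adically bounded by a polynomial in $l$.

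Let $v\in M$ have expansion $\sum v_jt^j$, with $v_j\in M_L$. Then $P_l(\theta)v\to v_0$ geometrically in the norm of $S_1$. In the norm of a fixed $S_\mu$ the sequence grows at most geometrically. Applying (1.1.1) to the Laurent coefficients of successive differences, we see that it converges over $S_{\mu'}$ for some $\mu'<1$. The same applies to $t^{-j}v$. Thus each $v_j$ lies in $M\otimes S_{\mu'}$ for some $\mu'<1$.

As $v$ runs through generators of $M$, finitely many $v_j$ generate $M\otimes S_1$, by approximation. By compactness they generate $M\otimes S_\mu$ for some $\mu<1$. Let $\mathcal B_\mu$ be the ring of functions on $\{|h|\ge\mu\}\subset\operatorname{Spa}\mathcal B_{\mathbb Q}$, and let $M_1\subset M_L$ be the $\mathcal B_\mu[\theta]$-module they generate. It is finite over $\mathcal B_\mu$.

The surjection $M_1\otimes_{\mathcal B_\mu}S_\mu\to M\otimes S_\mu$ is injective, as one sees on Laurent coefficients after mapping to $M_L\otimes\mathcal O$. Specializing $t$ shows that $M_1$ is projective. It is the kernel of $\theta^e$, so it is stable under the other derivations.

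Now glue $M_1\otimes\mathcal O$ on $|t|\le\beta$ to $M$ on $|t|\ge\alpha$. Residues along the earlier $t_i$ remain nilpotent, since this can be checked where $|t|=|h|=1$. On $\alpha^{1/p}\le|t|\le\beta$ the Frobenius structure carries $\varphi^*M_1$ onto $M_1$, both being kernels of $\theta^e$. It therefore extends as well. ∎

**1.3.2 Lemma.** *Let $S$ be a set of the $t_i$, and $V_S=V/(S)V$. There is a $c'$ such that, for $\lambda$ near $1$, there is an isomorphism $V\simeq V_S\otimes\mathcal O$ compatible with all derivations on the region $|g|\ge\lambda$, $|t_i|\le\lambda^{c'}$ $(t_i\in S)$.*

*Proof.* The operator $\Theta=\sum_{t_i\in S}\theta_i$ acts on $(S)^jV/(S)^{j+1}V$ as $j$ plus a nilpotent operator. Its generalized kernel in the formal completion along $S$ is thus a canonical copy of $V_S$, stable under the derivations and under $\varphi$. In solving for it recursively one divides at the $j$th step by a bounded power of $j$. So the resulting isomorphism converges on some region $|g|\ge\lambda$, $|t_i|\le\epsilon$. Pulling back by $\varphi$ replaces $(\lambda,\epsilon)$ by $(\lambda^{1/p},\epsilon^{1/p})$. ∎

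Write $V_0=V/(t_1,\dots,t_r)V$. It is an isocrystal on each component of $(A/(t_1,\dots,t_r),g)$.

**1.3.3 Corollary.** *Let $\gamma$ be a trait with $\operatorname{ord}\gamma(t_i)>c'\operatorname{ord}\gamma(g)$ for all $i$. Let $\gamma_0=\gamma_\xi$ be the homomorphism that kills the $t_i$ and agrees with $\gamma$ on the other coordinates. If $V_0$ is tame (resp. unipotent) at $\gamma_0$, so is $E$ at $\gamma$.*

*Proof.* By the lemma, $E_\gamma$ is the module $(V_0)_{\gamma_0}$ with its connection modified by $\sum N_i\,d\log\gamma(t_i)$. The residues $N_i$ are commuting nilpotent horizontal endomorphisms. Thus $E_\gamma$ is a successive extension of subquotients of $(V_0)_{\gamma_0}$. ∎

Let $Y$ be regular and $U$ the complement of a strict normal crossings divisor. An isocrystal on $(U,Y)$ is *semistable* if, on a covering by charts, it is unipotent at the standard traits along the divisor. It then has logarithmic extensions as in 1.3.1. It is also unipotent at *every* trait: apply 1.3.3, taking for the $t_i$ those coordinates of the divisor that have positive order. In particular the notion does not depend on the charts.

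## 2. Local Monodromy

### 2.1 Immediate extensions in characteristic zero.

Let $L$ be a complete algebraically closed extension of $\mathbb Q_p$. A point $y$ of a smooth Berkovich curve over $L$ has type 4 if $\mathcal H(y)$ is a proper immediate extension of $L$. Its local ring $F$ is then a field, and $y$ has a basis of neighborhoods that are disks. Every finite extension of $F$ is the local ring at a point of type 4 on a curve étale over the given one [Bk, 3.4.1, 3.6.1].

We use three known facts about connections on a disk.

(a) The radii of convergence of the local solutions are constant near a point of type 4 [K4, Theorem 4.5.15].

(b) Suppose that on an open disk the subsidiary radii at the Gauss point of radius $\rho$ are independent of $\rho$ near the boundary, and are not all equal. Then the module is a nontrivial direct sum [K3, Theorem 12.4.1].

(c) Suppose all subsidiary radii of $V$ at the Gauss point of radius $\rho$ equal $R<\rho$. After a tame extension, $V$ is a direct sum of modules $V_j$ such that all radii of $V_j^\vee\otimes V_j$ exceed $R$ [K3, Theorem 10.6.7]. Hence at least $\operatorname{rk}V$ subsidiary radii of $V^\vee\otimes V$ exceed $R$.

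The next statement is close to the structure theorems of [K4], and its Tannakian proof is in the manner of [An] and [K4].

**2.1.1 Proposition.** *Every differential module over $F$ becomes trivial over a finite extension of $F$.*

*Proof.* After a finite extension the differential Galois group is connected. If it is not trivial, it has a quotient $H$ equal to $\mathbb G_a$, to $\mathbb G_m$, or to a simple adjoint group. Any $a\in F$ has a primitive on a smaller disk, and $\exp(p^j\int a)$ converges there for large $j$. This excludes the first two cases.

In the third case let $V$ correspond to a nontrivial irreducible representation of $H$. It has no horizontal section near $y$, so its radii at $y$ are at most the radius of the point $y$. By (a) and (b) its subsidiary radii at all Gauss points near $y$ equal one number $R(V)<\rho$. Every such $V$ is faithful, so it generates all the others under tensor operations and subquotients. Hence $R(V)=R$ is independent of $V$.

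Now $V^\vee\otimes V$ is the sum of one trivial module and of nontrivial irreducible ones. Exactly one of its radii exceeds $R$. As $\operatorname{rk}V>1$, this contradicts (c). ∎

Let $L'/L$ be an immediate extension of complete algebraically closed fields. Let $U$ be open in the Berkovich affine $n$-space over $L$, and $M$ a module with integrable connection on $U$. Two points of $U(L')$ are *adjacent* if they have the form $\chi(0)$ and $\chi(u)$, where $|u|<1$ and $\chi$ is a map from the closed unit disk over $L'$ to $U$ such that $\chi^*M$ is trivial.

**2.1.2 Theorem.** *Every point of $U(L')$ is joined to a point of $U(L)$ by a finite chain of adjacent points.*

*Proof.* Let $a_1,\dots,a_n$ be its coordinates, and let $L_j\subset L'$ be the completed algebraic closure of $L(a_1,\dots,a_j)$. It suffices to join any $b\in U(L_j)$ to a point of $U(L_{j-1})$, and we may suppose $L_j\ne L_{j-1}$.

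By Cauchy's theorem $b$ is adjacent to all nearby points, so we may take $b$ algebraic over $L_{j-1}(a_j)$. The valued field $L_{j-1}(a_j,b)$ then defines a point of type 4 on a smooth curve over $L_{j-1}$ mapping to affine space. By 2.1.1 there are a map $\chi$ from the closed unit disk to $U$, defined over $L_{j-1}$, and a point $u\in O_{L_j}$, such that $\chi^*M$ is trivial and $\chi(u)=b$. The residue fields of $L_j$ and $L_{j-1}$ agree, so after a translation $|u|<1$. ∎

### 2.2 Constancy along a disk.

Let $E$ be a free isocrystal on $(A,f)$, with $\lambda_0$ and $c$ as in 1.2.2. Let $\psi:A\to\ell[T][[\tau]]$ be a homomorphism such that $\psi(f)$ is $\tau^m$ times a unit, with $m>0$, and choose a lifting of $\psi$. Then $M=\psi^*E$ is defined on the product of the annulus $\lambda_0\le|\tau|^m<1$ with the disk $|T|\le1$.

Let $G_j$ be the matrix of $\partial_T^{[j]}$. For a Berkovich point $s$ of the annulus, let $|\cdot|_s$ be the Gauss norm on the fiber over $s$, and put
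$$\Delta_N(s)=\max_{j\le N}|G_j|_s,\qquad\delta(s)=\limsup_N N^{-1}\log\Delta_N(s).$$
Thus $e^{-\delta(s)}$ is the intrinsic generic radius of convergence of the fiber.

The operator $\partial_T^{[N]}$ has norm at most $\Delta_N$. If $N$ is a power of $p$, then $|(Nk+j)!/(N!^k\,j!)|=|k!|\ge p^{-k}$ for $0\le j<N$. Therefore
$$\delta(s)=\inf_{N=p^a}N^{-1}\log\big(p\,\Delta_N(s)\big).\tag{2.2.0.1}$$
In particular $\delta$ is upper semicontinuous.

**2.2.1 Proposition.** *Let $s_0$ be a classical point of the annulus with $|\tau(s_0)|^{pm}\ge\lambda_0$. Suppose $u\in\ell[[\tau]]$ satisfies*
$$\delta(s_0)<-\operatorname{ord}(u)\log|\tau(s_0)|.$$
*If $\gamma$ and $\gamma'$ are obtained from $\psi$ by setting $T=0$ and $T=u$, then $E_\gamma\simeq E_{\gamma'}$.*

*Proof.* Let $\zeta_r$ be the Gauss point of radius $e^{-r}$. Write $\delta(r)=\delta(\zeta_r)$ and $r_0=-\log|\tau(s_0)|$. The function $\delta(r)$ is convex on $(0,pr_0]$.

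For $r\le r_0$ the Frobenius structure identifies the fiber over $\zeta_r$ with the pullback by $T\mapsto T^p$ of a scalar extension of the fiber over $\zeta_{pr}$. All the radii are at least $\lambda_0^c>|p|^{1/(p-1)}$. In this range Frobenius pullback replaces the radius by its $p$th root, by the theorem of Christol and Dwork [K3, 10.4.2]. So
$$\delta(pr)=p\,\delta(r)\qquad(r\le r_0).\tag{2.2.1.1}$$

Extend scalars to a complete algebraically closed field. Put $\zeta=\zeta_{r_0}$, $s_1=\zeta_{r_0/p}$ and $s_2=\zeta_{pr_0}$. Let $s_3$ be an interior point of the segment from $\zeta$ to $s_0$, and let $d_j$ be the logarithmic distance from $\zeta$ to $s_j$.

Let $h\ne0$ be a function on the annulus. The outgoing slopes of $\log|h|$ at $\zeta$ sum to zero, and those pointing into disks are $\le0$. The three slopes toward the $s_j$ thus have nonnegative sum. Since $\log|h|$ is convex on each of the three segments,
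$$\log|h(\zeta)|\sum_{j=1}^3d_j^{-1}\le\sum_{j=1}^3d_j^{-1}\log|h(s_j)|.$$
This inequality passes to maxima and upper limits. Hence
$$\sum_{j=1}^3\frac{\delta(s_j)-\delta(\zeta)}{d_j}\ge0.$$
By (2.2.1.1) the first two terms are $-\delta(r_0)/r_0$ and $\delta(r_0)/r_0$. Therefore $\delta(\zeta)\le\delta(s_3)$. Letting $s_3\to s_0$ and using semicontinuity gives $\delta(r_0)\le\delta(s_0)$.

Convexity and (2.2.1.1) now give $\delta(r)\le r\delta(r_0)/r_0<r\operatorname{ord}(u)$ for all $r\le r_0$. Lift $u$ to a multiple of $\tau^{\operatorname{ord}u}$. The series $\sum_jG_j(\tau,0)u^j$ converges over the Robba ring, and so does the corresponding series for the dual. It is the required horizontal isomorphism. ∎

### 2.3 Families of traits.

Let $k$ be algebraically closed and $E$ a free isocrystal on $(k[[x_1,\dots,x_n]],f)$. Fix an index set with an ultrafilter; limits and the words "almost all" refer to it. For each index $i$ let $\ell_i\supset k$ be algebraically closed, and give $\ell_i[[\tau]]$ a $\tau$-adic absolute value $|\cdot|_i$. Let $\mathbf O$ be the quotient of $\prod_i\ell_i[[\tau]]$ by the kernel of the multiplicative seminorm $\lim|\cdot|_i$.

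Let $\Omega$ be a complete algebraically closed field with a nontrivial absolute value of finite rational rank, containing $k$ as a coefficient field. Suppose given an isometric $k$-algebra embedding $O_\Omega\to\mathbf O$.

A point $b\in\mathfrak m_\Omega^n$ with $f(b)\ne0$ is represented by a family of traits $\gamma_i$, defined for almost all $i$. By 1.2.4 the modules $E_{\gamma_i}$ are, for almost all $i$, independent of the representatives. They are also unchanged if $b$ is moved by less than $|f(b)|^c$. We say that $E$ is *tame at $b$* if it is tame at almost all $\gamma_i$. This notion is compatible with substitution of power series.

**2.3.1 Theorem.** *$E$ is tame at every such point $b$.*

We may assume that $f$ is not a unit. Choose $z_1,\dots,z_r\in\mathfrak m_\Omega$ whose absolute values are a $\mathbb Q$-basis of the value group. Let $C\subset\Omega$ be the completed algebraic closure of $k(z)$. Then $\Omega/C$ is immediate. We first treat points of $C$, by the method of [K1, III].

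Recall the following from [K2]. A *monomial field* $F$ is the completion of a field $k(z_1,\dots,z_r)$ in which the $|z_j|$ are multiplicatively independent. Its Robba ring $\mathcal R^F$ consists of the Laurent series over $W(k)_{\mathbb Q}$ that converge at the polyradius $|z|^s$ for all small $s>0$. A finite separable extension $F'/F$ is again monomial, and lifts to a map $\mathcal R^F\to\mathcal R^{F'}$ preserving series with integral coefficients. The main theorem of [K2] (see also [K1, III, 5.1.8]) says that a free $\mathcal R^F$-module with integrable connection and Frobenius structure is unipotent over some $\mathcal R^{F'}$.

**2.3.2 Proposition.** *Theorem 2.3.1 holds for $b\in\mathfrak m_C^n$.*

*Proof.* Moving $b$ slightly, we may suppose that its coordinates are Laurent polynomials in the coordinates $z$ of a monomial field $F\subset C$. By Perron's algorithm, a monomial change of the $z_j$, keeping $|z_j|<1$, makes finitely many given monomials of absolute value $<1$ into polynomials. Such a change also makes a given nonzero power series into a monomial times a unit. After pulling back, we may thus assume that $E$ is an isocrystal on $(k[[z]],f)$ with $f=z_1\cdots z_r$, and that $b=z$.

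Choose $F'\subset C$, with coordinates $z'$, over whose Robba ring $E$ is unipotent. Write $z_j=\sum_\nu a_{j\nu}z'^\nu$ with $a_{j\nu}\in W(k)$. Let $\psi_j$ be the finite sum of those terms for which $a_{j\nu}$ is a unit and $|z'^\nu|\ge|f|^{c+1}$.

At the polyradius $|z'|^s$ we have $|z_j-\psi_j|<|f|^{cs}$ for small $s$. Indeed the terms divisible by $p$ contribute at most $|p|^{1/2}$ when $s$ is small. By (1.2.2.1), $\psi^*E$ has intrinsic radius $1$ at these polyradii. Also $|z-\psi(z')|<|f|^c$ in $C$. After another monomial change we may replace $(E,z)$ by $(\psi^*E,z')$.

Let $\beta(w)\ge0$ be minus the logarithm of the intrinsic radius of $E$ at the polyradius $e^{-w}$, and put $w_0=-\log|z|$. We have arranged that $\beta(sw_0)=0$ for all small $s$. The function $\beta$ is convex, and is locally the maximum of finitely many affine functions with rational slopes [KX, Theorem 3.3.9].

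Any of these affine functions attaining the maximum at $sw_0$ vanishes along the ray. It is then zero, since the entries of $w_0$ are linearly independent over $\mathbb Q$. Hence $\beta=0$ on a neighborhood $N$ of $sw_0$. By 1.2.2, $\beta(w)\to0$ as $w\to0$, so $\beta=0$ on $(0,1]\cdot N$ by convexity.

For almost all $i$ the vector $(\operatorname{ord}\gamma_i(z_j))_j$ lies in the cone spanned by $N$. A lifting of $\gamma_i$ then maps the generic disks near the boundary into polydisks $|\xi_j|<|z_j|$ on which the Taylor series of $E$ converges. So $E$ is tame at $\gamma_i$. ∎

### 2.4 Untilting.

We now prove theorem 2.3.1. Choose $0\ne\varpi\in\mathfrak m_C$, and raise all the absolute values of §2.3 to a common power so that $|\varpi|=|p|$. If $\varpi$ is chosen small enough, then $|f(b)|>\lambda_0^{1/p}$.

The ring $W(O_\Omega)/(p-[\varpi])$ is the ring of integers of a complete algebraically closed field $\Omega^\sharp$. This field has the same value group and residue field as $\Omega$, and $O_{\Omega^\sharp}/p=O_\Omega/\varpi$ [FF, §2.2]. Define $C^\sharp$ in the same way. Then $\Omega^\sharp/C^\sharp$ is immediate.

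Let $U$ be the region $|x_j|<1$, $|f|>\lambda_0^{1/p}$ over $C^\sharp$. A point of $U(\Omega^\sharp)$ determines a point of $\mathfrak m_\Omega^n$ modulo $\varpi$. Since $|\varpi|<\lambda_0^c$, it makes sense to say that $E$ is tame at a point of $U(\Omega^\sharp)$. The given $b$ arises in this way, and $E$ is tame at the points of $U(C^\sharp)$ by 2.3.2. In view of theorem 2.1.2, the next lemma completes the proof.

**2.4.1 Lemma.** *If $E$ is tame at one of two adjacent points of $U(\Omega^\sharp)$, it is tame at the other.*

*Proof.* We first realize $\Omega^\sharp$ by classical points. Let $\mathbf A$ be the quotient of $\prod W(\ell_i)[[\tau]]$ by the families whose Gauss norms of radius $|\tau|_i$ tend to $0$. It is $p$-adically complete and $\mathbf A/p=\mathbf O$. So $O_\Omega\to\mathbf O$ lifts to a $W(k)$-algebra map $W(O_\Omega)\to\mathbf A$.

Represent the image of $[\varpi]$ by $(w_i)$, and let $e_i$ be the order of $w_i\bmod p$. For almost all $i$ we have $0<e_i<\infty$. Then $w_i-p$ has a zero $s_i$ in the open unit disk, and $|\tau(s_i)|^{e_i}\le|p|$.

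A family representing $0$ in $\mathbf A$ lies, for each $N$ and almost all $i$, in $(p^N,\tau^{Ne_i})$. Evaluation at the $s_i$ therefore maps $\mathbf A$ to the metric ultraproduct of the residue fields of the $s_i$. This map kills $p-[\varpi]$ and preserves $|p|$. It thus induces an isometric embedding of $\Omega^\sharp$ in that ultraproduct.

Let the adjacent points be $\chi(0)$ and $\chi(u)$. By (1.2.2.1) we may change $\chi$ modulo $p$, and so assume that it is a polynomial map. Lift $u$ and the coefficients of $\chi$ to $W(O_\Omega)$, and represent them by families. For almost all $i$ we obtain $u_i\in W(\ell_i)[[\tau]]$ and a map $\chi_i$ lifting a homomorphism $\psi_i:k[[x]]\to\ell_i[T][[\tau]]$. Moreover $\chi_i(s_i,T)\to\chi(T)$ and $u_i(s_i)\to u$. We check the hypotheses of 2.2.1.

The function $f\circ\chi$ has no zeros on the disk, so its constant term strictly dominates its other coefficients. This term has absolute value greater than $\lambda_0^{1/p}>|p|$, so the property can be read modulo $p$, that is, in $O_\Omega/\varpi$. Hence for almost all $i$, $\psi_i(f)$ is $\tau^{m_i}$ times a unit, and $|\tau(s_i)|^{m_i}\to|f(\chi(0))|>\lambda_0^{1/p}$.

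Functions on $X_{\lambda_0}$ are uniform limits of elements of $W(k)_{\mathbb Q}[x,1/f]$ on each region $|x|\le\rho<1$. For fixed $N$, the numbers $\Delta_N(s_i)$ therefore tend to the corresponding number for $\chi^*E$. That connection is trivial, so (2.2.0.1) gives $\delta(s_i)\to0$. On the other hand
$$\lim|\tau(s_i)|^{\operatorname{ord}(u_i\bmod p)}\le\max(|u|,|p|)<1.$$
So 2.2.1 applies for almost all $i$. The two families of traits it compares represent the points determined by $\chi(0)$ and $\chi(u)$. ∎

## 3. Semistable Reduction

### 3.1 Valuations.

Let $B$ be an $F$-finite noetherian domain with fraction field $K$. Let $0\ne f\in B$, and let $E$ be an isocrystal on $(D(f),\operatorname{Spec}B)$. By a *valuation* $v$ we mean a valuation of $\bar K$ with $B\subset O_v$. By Abhyankar's inequality its rational rank is finite, and so is its residual transcendence degree over its center. A *model* of $v$ is a finitely generated $B$-subalgebra of $O_v$.

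Gabber's uniformization theorem [ILO, VII 1.1] has the following consequence. Given a model and a nonzero element of it, there is a larger model which is a chart, and in which that element is a unit times a monomial in the coordinates. After localizing, we may assume that any set of the coordinates occurring in the monomial generates a prime ideal. If $E$ is tame at the standard traits along some of these coordinates, it becomes unipotent there after we adjoin roots of them of order prime to $p$.

Call a model *tame* if it has an element $h\ne0$ such that $E$ is tame at all of its traits with $\gamma(h)\ne0$. A model containing a tame model is tame. Standard traits are injective, so a tame model is contained in a model that is a chart on which $E$ is semistable.

**3.1.1 Theorem.** *(i) Every valuation has a tame model.*

*(ii) There are $0\ne h\in B$ and a monic separable polynomial $P\in B[T]$ such that $E$ is tame at every trait $\gamma$ of $B$ for which $\gamma(h)\ne0$ and $\gamma(P)$ splits.*

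*Proof.* We use induction on the $p$-rank of $B$. In proving (i) we may replace $B$ by a model and $f$ by a nonzero multiple.

*Step 1: (i) implies (ii).* The space of valuations is quasi-compact. So there are tame models $B_1,\dots,B_s$ such that every $O_v$ contains one of them. They lie in a finite normal extension $L/K$. Let $\tilde B$ be the normalization of $B$ in $L$, and choose $P$ so that its splitting field is the separable closure of $K$ in $L$.

Choose $h$ and a power $q$ of $p$ so that the $B_j$ lie in $\tilde B[1/h]$, the elements occurring in their tameness are invertible there, and the $q$th power of each element of $\tilde B$ is a polynomial over $B[1/h]$ in the roots of $P$. A trait as in (ii) extends to $\tilde B[1/h]\to\ell((\tau^{1/q}))$. There is a valuation $v$ for which $O_v\cap\tilde B[1/h]$ is the inverse image of $\ell[[\tau^{1/q}]]$. We thus get a trait of some $B_j$, and $E$ is tame at $\gamma$.

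*Step 2: (i) for $v$ of rank at most one.* We may assume that $B$ is a chart, that $E$ is free, and that the residue field $k$ of $v$ is algebraic over that of the center $\mathfrak p$. If $v(f)=0$, the model $B[1/f]$ is tame by 1.2.4. So suppose $v(f)>0$.

Choose coordinates $(x,y)$, with $x$ a regular system of parameters at $\mathfrak p$. Let $B_\infty\subset O_v$ be the strict henselization of $B_{\mathfrak p}[y^{1/p^\infty}]$. It is a union of flat local extensions of $B_{\mathfrak p}$, all with maximal ideal generated by $x$. It is therefore noetherian [EGA, $0_{\rm III}$ 10.3.1.3], and it is a chart with coordinates $x$ and completion $k[[x]]$.

Suppose $v$ has no tame model over $B_\infty$. For each model $B'$ choose a trait $\gamma_{B'}$ at which $E$ is not tame. Then $\gamma_{B'}(f)$ is not a unit, and we normalize the absolute value so that $|\gamma_{B'}(f)|=|f|_v$. On the directed set of models take an ultrafilter containing the final segments.

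Any inequality between the values of powers of $f$ and of an element $a\in O_v$ is expressed by an element of $O_v$, and this element lies in all large models. Hence $\lim|\gamma_{B'}(a)|=|a|_v$. We obtain an isometric embedding $O_\Omega\to\mathbf O$, where $\Omega$ is the completion of $\bar K$. Almost all $\gamma_{B'}$ extend to $k[[x]]$, compatibly with the map $k[[x]]\to O_\Omega$. They represent the point $x\in\mathfrak m_\Omega^n$, which contradicts theorem 2.3.1.

So there is a model $B'$ over $B_\infty$ which is a chart, with coordinates $x'$, on which $E$ is semistable. It remains to descend it. We can write $B'=B'_1\otimes_{B_1}B_\infty$. Here $B_1$ is étale over $B[y_1]$, with $y_1=y^{1/p^j}$ for some $j$, and $B'_1\subset B'$ is a model over $B$. We may suppose that $B_1'$ contains $x'$, and that $f$ is a unit times a monomial in it.

Since $B'_1\to B'$ is flat, $B'_1$ is regular near the center of $v$. The module $\Omega^1_{B'}$ is the quotient of $\Omega^1_{B'_1}\otimes B'$ by the $dy_1$. So $dx'$ and $dy_1$ generate $\Omega^1_{B_1'}$ near the center, and they form a basis by a count of $p$-ranks. After localization, $B'_1$ is thus a chart with coordinates $(x',y_1)$.

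A standard trait of $B'$ sends $y_1$ to constants, because $y_1$ has $p$-power roots of all orders in $B'$. It therefore restricts to a standard trait of $B'_1$. Hence $E$ is semistable on $B'_1$, and $B'_1$ is tame.

*Step 3: (i) in general.* Let $v_1$ be the coarsening of $v$ of rank one. Its valuation ring is a localization of $O_v$. By step 2 and uniformization we may assume that $B$ is a chart and $f=t_1\cdots t_rg$ as in §1.3, where $r\ge1$, $v_1(t_i)>0$, $v_1(g)=0$, and $B[1/g]$ is tame. After adjoining roots of the $t_i$, proposition 1.3.1 gives an extension $V$, and hence an isocrystal $V_0$ on $(B/(t_1,\dots,t_r),g)$.

Let $\mathfrak p$ be the center of $v_1$. It contains the $t_i$ and not $g$. By induction, (ii) holds for $V_0$ on $B/\mathfrak p$. Lift the resulting $h$ and $P$ to $B$. Let $u_1,\dots,u_a\in B$ be a regular system of parameters of $B_{\mathfrak p}$. Multiplying $h$ by an element outside $\mathfrak p$, we may assume that $h\mathfrak p\subset(u)$, and that $h$ is divisible by $g$, by the discriminant of $P$, and by an $a\times a$ minor of the Jacobian matrix of $u$.

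Take $N>\max(3,c+1,c')$, where $c$ is the constant of 1.2.2 for $V_0$ and $c'$ that of 1.3.2. The roots of $P$ and the elements of $h^{-N}\mathfrak p$ lie in $O_v$, so they generate a model $B'$. We claim that it is tame.

Let $\gamma$ be a trait of $B'$ with $\gamma(h)\ne0$. If $\gamma(h)$ is a unit, then $\gamma$ gives a trait of the tame ring $B[1/g]$. Otherwise let $\mu=\operatorname{ord}\gamma(h)>0$, so that $\gamma(\mathfrak p)\subset(\tau^{N\mu})$.

By Hensel's lemma there is a $\gamma'=\gamma_\xi$ with $\gamma'(u)=0$ and $\gamma'\equiv\gamma\bmod\tau^{(N-1)\mu}$. Then $\gamma'(h)\ne0$, so $\gamma'(\mathfrak p)=0$. By Hensel's lemma again, $\gamma'(P)$ splits. Thus $V_0$ is tame at $\gamma'$. The trait $\gamma_0$ of 1.3.3 is congruent to $\gamma'$ modulo $\tau^{(N-1)\mu}$, so $V_0$ is tame at $\gamma_0$ by 1.2.4. By 1.3.3, $E$ is tame at $\gamma$. ∎

### 3.2 Globalization.

Call an integral scheme *resolvable* if, for each alteration $Y$ of it and each proper closed subset $Z\subset Y$, there is a projective alteration $Y'\to Y$ with $Y'$ regular and the inverse image of $Z$ a strict normal crossings divisor. An integral scheme of finite type and dominant over an excellent resolvable scheme is resolvable [Te, Theorem 4.3.1]; the method is that of [dJ]. The following lemma is a variant of Gabber's partial algebraization [ILO, V].

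**3.2.1 Lemma.** *An integral scheme of finite type over an $F$-finite complete noetherian local ring is resolvable.*

*Proof.* By Cohen's theorem and the result just quoted, it suffices to treat $R=\kappa[[x_1,\dots,x_n]]$. We use induction on $n$, the case $n=0$ being clear.

Given $(Y,Z)$, blow up $Z$ and replace $R$ by some $R^{1/p^j}$. Passing to a further alteration, we may assume that $Y$ is the blowup of an ideal $I$ in a finite, generically étale $R$-algebra $R'$. Choose a nonzero nonunit $f\in I\cap R$ that vanishes on $Z$ and such that $R'[1/f]$ is étale over $R$. After a change of variables, $f$ is a unit times a distinguished polynomial in $x_n$. Then $R$ is the completion of $R_0=\kappa[[x_1,\dots,x_{n-1}]][x_n]$ along that polynomial.

By Elkik's theorem [El, Théorème 5], $R'$ descends to the henselization of $R_0$ along the polynomial. So does $I$, since it contains $f$. Hence $Y=Y_1\times_{R_1}R$, where $Y_1$ is an alteration of an étale $R_0$-algebra $R_1$. By induction $Y_1$ has a regular projective alteration on which $f$ defines a strict normal crossings divisor. The map $R_1\to R$ is regular, so any component of the pullback of this alteration will do. ∎

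**3.2.2 Theorem.** *Let $X$ be an integral $F$-finite noetherian scheme, $U$ a dense open subset, and $E$ an overconvergent $F$-isocrystal on $(U,X)$.*

*(i) There is a finite extension $L$ of the function field of $X$ with the following property. Let $\pi:Y\to X$ be dominant, generically finite and of finite type, with $Y$ integral and regular. Suppose that the function field of $Y$ contains $L$, and that $\pi^{-1}(X\smallsetminus U)$ is a strict normal crossings divisor. Then $\pi^*E$ is semistable.*

*(ii) Finitely many such $Y$ cover $X$ for the alteration topology.*

*(iii) If $X$ is of finite type over an $F$-finite complete noetherian local ring, some such $Y$ is a projective alteration of $X$.*

*Proof.* For (i) we may assume that $X$ is affine. By 3.1.1 and quasi-compactness there are finitely many charts on which $E$ is semistable, such that each $O_v$ contains one of them. Let $L$ contain them all. The local ring of $Y$ at the generic point of a component of the divisor then contains one of these charts. A standard trait along that component restricts to a trait of the chart, so $E$ is unipotent there.

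Parts (ii) and (iii) follow by applying [ILO, VII 1.1] and lemma 3.2.1, respectively, to the normalization of $X$ in $L$. ∎

## 4. Finiteness

### 4.1 The ring $\mathcal D^\dagger$.

From now on $k$ is perfect and charts are of finite type over a power series ring over $k$. Their liftings carry the $p$-adic topology. We write $\hat{\mathcal D}^{(m)}$ and $\mathcal D^\dagger$ for the usual sheaves, tensored with $\mathbb Q$.

On a chart, the ring $D^\dagger$ of sections consists of the $\sum a_I\partial^{[I]}$ with $|a_I|\le C\eta^{|I|}$ for some $C$ and some $\eta<1$. By 1.2.2 it acts on every isocrystal. For $W(k)[[x]]$ it is the ring of [C3]. Crew completes along the maximal ideal, but the basic operators of level $m$ tend $p$-adically to $0$ in level $m+1$, so the union over $m$ is the same.

We use the following standard facts ([B1, §3], [C3, §3]; for the present setting, [Ca, Chapter 3]). The $\hat{\mathcal D}^{(m)}$ are coherent, with noetherian rings of sections on affines, and theorems A and B hold. The transition maps are flat. A coherent $\mathcal D^\dagger$-module descends to a finite level, where it has a coherent integral model.

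By an *LB space* we mean a countable increasing union of $\mathbb Q_p$-Banach spaces with continuous inclusions. A subset is bounded if it is bounded in one of them. Examples are $D^\dagger$ and finite projective $\mathcal A^\dagger_f$-modules. By Baire's theorem, for a bounded surjection of LB spaces, the unit ball of each Banach space in the target lifts to a bounded set.

For $V$ an LB space or a Fréchet space, let $V\{\partial\}$ be the space of formal sums $\sum_k\partial^{[k]}\otimes v_k$ such that the $p^{-\lfloor\epsilon k\rfloor}v_k$ are bounded for some $\epsilon>0$. By the last remark this functor is exact on LB spaces. In particular $D^\dagger\otimes_{\mathcal A}V=V\{\partial_1\}\cdots\{\partial_n\}$ for a finite $\mathcal A_{\mathbb Q}$-module $V$.

A sequence of operators $P_j$ on $V$ is *moderate* if $\bigcup_jp^{\lceil\epsilon j\rceil}P_j(\mathfrak B)$ is bounded for every bounded set $\mathfrak B$ and every $\epsilon>0$. By 1.2.2 the $\partial_i^{[j]}$ are moderate on an isocrystal.

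### 4.2 Spencer resolutions.

For an operator $\partial$ put $d(P\otimes z)=P\partial\otimes z-P\otimes\partial z$.

**4.2.1 Lemma.** *If the $\partial^{[j]}$ are moderate on $V$, the sequence*
$$0\to V\{\partial\}\xrightarrow{d}V\{\partial\}\to V\to0$$
*is exact, and has a bounded linear splitting.*

*Proof.* The equation $d(\sum_{k\ge1}\partial^{[k-1]}\otimes z_k)=\sum\partial^{[k]}\otimes v_k$ means that
$$v_0=-\partial z_1,\qquad v_k=kz_k-\partial z_{k+1}.\tag{4.2.1.1}$$
If $\sum\partial^{[k]}v_k=0$, its unique solution in $V\{\partial\}$ is
$$z_k=\sum_{l\ge k}\frac{\partial^{[l-k]}v_l}{k\binom lk}.$$
The required estimates follow from $|k\binom lk|\ge1/l$. ∎

The next lemma takes the place of the comparison theorem of [CT].

**4.2.2 Lemma.** *Let $t$ be a coordinate, $\partial=\partial_t$ and $\theta=t\partial$. Let $h\neq0$ not be a zero divisor modulo $t$. Let $V$ be a finite projective $\mathcal A^\dagger_h$-module with an action of $\theta$, such that $\theta^eV\subset tV$ and the $\binom\theta j$ are moderate. Put $V'=V\otimes\mathcal A^\dagger_{th}$. Then*
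$$0\to V\{\partial\}\xrightarrow{d}(t^{-1}V)\{\partial\}\to V'\to0$$
*is exact.*

*Proof.* Every element of $V'$ is a sum $\sum_jt^{-j-1}v_j$ with $v_j\in V$ decreasing geometrically. We use two observations. First, $(\theta+i)^e$ maps $t^{-i}V$ into $t^{-i+1}V$. Second, an integer-valued polynomial in $\theta$ is an integral combination of the $\binom\theta l$, so a sequence of them of degree $O(j)$ is moderate. In particular the $\partial^{[j]}=t^{-j}\binom\theta j$ are moderate on $V'$.

To prove surjectivity, fix $j$ and consider the Lagrange polynomials for the nodes $-1,\dots,-j-1$:
$$\Lambda_k=(-1)^k\binom{\theta+k}k\binom{\theta+j+1}{j-k},\qquad0\le k\le j.$$
Put $S_k=\Lambda_0+\dots+\Lambda_k$, so that $S_{-1}=0$ and $S_j=1$. Then
$$S_k^e-S_{k-1}^e=\binom{\theta+k}kQ_{jk},$$
where $Q_{jk}$ is integer-valued, has degree at most $ej$, and is divisible by $\prod_{i=k+2}^{j+1}(\theta+i)^e$. Since $\binom{\theta+k}k=\partial^{[k]}t^k$, we get
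$$t^{-j-1}v_j=\sum_{k=0}^j\partial^{[k]}w_{jk},\qquad w_{jk}=t^{k-j-1}Q_{jk}(\theta-j-1)v_j\in t^{-1}V.$$
By (1.1.2), division by powers of $t$ inside $V$ preserves boundedness. So the $w_{jk}$ decrease geometrically with $j$, and $\sum_k\partial^{[k]}\otimes\sum_{j\ge k}w_{jk}$ is a preimage.

Next we show that $z\in V'$ and $\theta z\in V$ imply $z\in V$. Let $R_l=\binom{\theta+l}l^e$. Then $z-R_lz\in V$, because $\theta$ divides $1-R_l$. The operator $R_l$ maps the terms of $z$ of pole order at most $l$ into $V$. Its value on the remaining terms tends $p$-adically to $0$. So $z\in V'\cap(V\otimes\hat{\mathcal A}_{h,\mathbb Q})$, which is $V$ by (1.1.2).

Finally let $\sum\partial^{[k]}\otimes v_k\in(t^{-1}V)\{\partial\}$ map to $0$. By 4.2.1 the equations (4.2.1.1) have a unique solution in $V'\{\partial\}$. By induction on $k$ and the last paragraph, every $z_k$ lies in $V$. By (1.1.2) the solution lies in $V\{\partial\}$. ∎

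If $V$ is an isocrystal on $(A,h)$, both lemmas apply. Comparing them gives
$$V'/V\simeq(t^{-1}V/V)\{\partial\}.\tag{4.2.2.1}$$

### 4.3 Direct images.

Fix an isocrystal $E$ on $(A,f)$. Put $\mathcal X=\operatorname{Spf}\mathcal A$, and let $q:\mathcal P\to\mathcal X$ be a projective space of dimension $N$. For a nonzero homogeneous polynomial $h$ divisible by $f$, write $E(^\dagger h)$ for the sheaf on $\mathcal P$ obtained by pulling back $E$ and allowing overconvergent poles along $h$.

For a finite list $g$ of nonzero homogeneous polynomials, let $\mathcal K(g;h)$ be the Čech complex
$$E(^\dagger h)\to\bigoplus_iE(^\dagger hg_i)\to\bigoplus_{i<j}E(^\dagger hg_ig_j)\to\cdots.$$
By construction there are distinguished triangles
$$\mathcal K(g,h';h)\to\mathcal K(g;h)\to\mathcal K(g;hh')\to.\tag{4.3.0.1}$$

Suppose $h^a\in(g)$ modulo $p$ on an affine open. Then for $\lambda$ near $1$ the region $|h|\ge\lambda$ is covered by the regions $|g_i|\ge\lambda^a$, and $\mathcal K(g;h)$ is acyclic there by Tate's theorem. With (4.3.0.1), this shows that up to quasi-isomorphism $\mathcal K(g;h)$ depends only on the subset $\Sigma=V(g)\smallsetminus V(h)$ of $\mathbb P^N_A$, and that it can be computed with local equations. Put
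$$\Gamma(\Sigma)=Rq_*\big(\Omega^\bullet_{\mathcal P/\mathcal X}\otimes\mathcal K(g;h)\big).$$
This is a bounded complex of $\mathcal D^\dagger_{\mathcal X}$-modules.

By the *local case* we mean that $A=k[[x_1,\dots,x_n]]$ and $f$ is not a unit. In that case let $\mathcal O_\eta$, for $\eta\le1$, be the ring of functions on the polydisk $|x|<\eta$. By transposition it is a right $\hat D^{(m)}$-module when $\eta$ is near $1$, and $\mathcal O_1$ is a right $D^\dagger$-module.

**4.3.1 Definition.** *A bounded complex $M$ of $\mathcal D^\dagger_{\mathcal X}$-modules is* finite *if its cohomology sheaves are coherent and if, in the local case, each cohomology group of $\mathcal O_1\otimes^L_{D^\dagger}R\Gamma(\mathcal X,M)$ has finite dimension over $W(k)_{\mathbb Q}$.*

Finite complexes are stable under shifts, cones and direct summands.

**4.3.2 Proposition.** *Let $Y\subset\mathbb P^N_A$ be a regular integral closed subscheme on which $f=0$ is a strict normal crossings divisor and $E$ is semistable. In the local case assume that $(x_1,\dots,x_n)\mathcal O_Y$ is invertible. Then $\Gamma(Y\smallsetminus V(f))$ is finite.*

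*Proof. Step 1: local structure.* Near a point of $Y$ choose coordinates $(u,t,y)$ on $\mathcal P$. Here $u_1,\dots,u_s$ define $Y$, and $f$ is a unit times a monomial in $t_1,\dots,t_r$ on $Y$, with every $t_i$ occurring. Let $\mathcal Y$ be defined by $u=0$. Let $E_Y$ be the pullback of $E$ to $\mathcal Y$, and $V$ its logarithmic extension.

Apply (4.2.2.1) to each $u_i$ in turn. We find that $\mathcal K(u;f)$ has a single cohomology sheaf $\mathcal M$, and that on affine opens
$$\mathcal M\simeq\big((u_1\cdots u_s)^{-1}E_Y\big)\{\partial_{u_1}\}\cdots\{\partial_{u_s}\}.$$

For a subset $J$ of the coordinates $(t,y)$, let $t_J$ be the product of the $t_i$ in $J$. The maps $d$ of §4.2, one for each of these coordinates, make
$$\mathrm{Sp}=\bigoplus_J\mathcal D^\dagger_{\mathcal P}\otimes_{\mathcal O_{\mathcal P}}t_J^{-1}V$$
into a complex of coherent $\mathcal D^\dagger_{\mathcal P}$-modules. Its last term maps to $\mathcal M$ by $P\otimes v\mapsto P(v/u_1\cdots u_s)$.

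This is a resolution. Indeed we apply 4.2.2 to $t_1,\dots,t_r$ in turn, then 4.2.1 to the $y_j$, using the exactness of $\{\partial\}$ for the remaining variables. The moderation required in 4.2.2 holds on $E_Y$, hence on the intermediate modules by (1.1.2).

So $\mathcal M$ is coherent. It descends to a coherent $\hat{\mathcal D}^{(m)}_{\mathcal P}$-module $\mathcal M^{(m)}$. By flatness and noetherianity we can take $m$ so large that, on each member of a finite covering, $\mathcal M^{(m)}$ is resolved by the level $m$ version of $\mathrm{Sp}$.

*Step 2: coherence.* We recall an argument of Huyghe [Hu]. The tangent sheaf of $\mathcal P$ is globally generated. So the graded ring of the integral operators of level $m$ is generated over $\mathcal O$ by finitely many global sections.

Let $M$ be a $p$-torsion-free integral model of a coherent $\hat{\mathcal D}^{(m)}_{\mathcal P}$-module. For a good filtration, $\operatorname{gr}(M/p)$ is then a coherent sheaf on a projective space over a polynomial ring over $A$. By Serre's theorems, for $a\gg0$ the sheaf $(M/p)(a)$ is globally generated and has no $H^1$. Its sections therefore lift to $M(a)$.

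Consequently $\mathcal M^{(m)}$ has a left resolution by finite sums of modules $\hat{\mathcal D}^{(m)}_{\mathcal P}\otimes\mathcal O(-a)$. Let $\omega$ be the canonical sheaf of $\mathbb P^N$. The relative de Rham complex of such a module resolves $\hat{\mathcal D}^{(m)}_{\mathcal X}\hat\otimes\,\omega(-a)$. Its direct image is, up to shift, the finite free module $\hat{\mathcal D}^{(m)}_{\mathcal X}\otimes H^N(\mathbb P^N,\omega(-a))$. The same holds for $\mathcal D^\dagger$. Up to shift, $\Gamma(Y\smallsetminus V(f))$ is therefore $\mathcal D^\dagger_{\mathcal X}\otimes F$, where $F$ is a bounded above complex of finite free $\hat D^{(m)}$-modules. Its cohomology is coherent.

*Step 3: the local case.* Fix $\eta_0<1$ close to $1$, and let $\eta$ be $\eta_0$ or $1$. The sheaf $\omega_\eta=\omega\hat\otimes\mathcal O_\eta$ is a right $\hat{\mathcal D}^{(m)}_{\mathcal P}$-module. The resolution of step 2 identifies $\mathcal O_\eta\otimes F$, up to shift, with
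$$R\Gamma\big(\mathcal P,\ \omega_\eta\otimes^L_{\hat{\mathcal D}^{(m)}}\mathcal M^{(m)}\big).$$
The resolution of step 1 identifies $\omega_\eta\otimes^L\mathcal M^{(m)}$, on an affine open and up to shift, with the logarithmic de Rham complex of $V$ on the region $\mathcal Y_\eta$ of $\mathcal Y$ where $|x|<\eta$. We claim that restriction from $\mathcal Y_1$ to $\mathcal Y_{\eta_0}$ is a quasi-isomorphism.

The ideal $(x)\mathcal O_Y$ is locally generated by a monomial $t^a$, so $\mathcal Y_\eta=\{|t^a|<\eta\}$. Cover it by the regions $|t_i|<1$, for those $i$ with $a_i>0$. The intersections are the quasi-Stein spaces
$$U_S=\{|t^a|<\eta,\ |t_i|<1\text{ for }t_i\in S\}.$$
By 1.3.2 with $g=1$, we have $V=V_S\otimes\mathcal O$ on $U_S$.

Expand sections by total degree $j$ in the variables of $S$. The region $U_S$ is stable under contraction of these variables, and each affinoid in it can be slightly dilated. So the components decrease geometrically on each affinoid. The operator $\Theta=\sum_{t_i\in S}\theta_i$ is homotopic to zero. In degree $j$ it is $j$ plus a nilpotent operator, so it is invertible on the part of positive degree. The complex is thus quasi-isomorphic to its part of degree $0$, which does not depend on $\eta$. This proves the claim.

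Hence $\mathcal O_1\otimes F\to\mathcal O_{\eta_0}\otimes F$ is a quasi-isomorphism of complexes of Fréchet spaces, and its components are completely continuous. By the nonarchimedean form of Schwartz's theorem (cf. [Ki]), each cohomology group has finite dimension. ∎

### 4.4 Coherence.

Let $T_0,\dots,T_N$ be the homogeneous coordinates.

**4.4.1 Lemma.** *Let $\Sigma=V(g)\smallsetminus V(h)$ with $T_0f$ dividing $h$, so that $\Sigma\subset\mathbb A^N_A$. Let $Q\in A[T][1/h][T']$ be monic in $T'$, of degree $\nu>0$. Let $\Sigma'\subset\Sigma\times\mathbb A^1\subset\mathbb P_A^{N+1}$ be its zero set. Then $\Gamma(\Sigma)[-2]$ is a direct summand of $\Gamma(\Sigma')$ in the derived category.*

*Proof.* The sheaf of rings $\mathcal O_h^{(m)}$ is an inverse limit of successive extensions of the sheaves $\mathcal O(mi\deg h)$, $i\ge0$, on $\mathbb P^N_A$. So it has no higher direct images. Thus $\Gamma=\Gamma(\Sigma)$ and $\Gamma'=\Gamma(\Sigma')$ are explicit Čech–de Rham complexes, formed from $E$ and the weak completions of the rings $\mathcal A[T][1/hg_J]$, $\mathcal A[T,T'][1/hg_J]$ and $\mathcal A[T,T'][1/hg_JQ]$.

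On the terms in which $Q$ is inverted, take the coefficient of $dT'/T'$ in the expansion at $T'=\infty$. This operation increases degrees at most linearly, so it extends to weak completions. It kills polynomials in $T'$ and derivatives with respect to $T'$, and it commutes with the other differential operators. It therefore defines a $\mathcal D^\dagger_{\mathcal X}$-linear map $\operatorname{Res}:\Gamma'\to\Gamma[-2]$.

Now adjoin to the terms in which $Q$ is inverted the expressions $\alpha\log Q$, for $\alpha\in\Gamma$. For $I\ne0$ the function $\partial^{[I]}\log Q$ has pole order $O(|I|)$ and $p$-adic norm at most $|I|$. So $\mathcal D^\dagger_{\mathcal X}$ acts on the enlarged complex $\Gamma''$, and we have an exact sequence
$$0\to\Gamma'\to\Gamma''\to\Gamma[-1]\to0.$$
Since $\operatorname{Res}(\alpha\wedge dQ/Q)=\pm\nu\alpha$, its pushout along $\operatorname{Res}$ is the cone of multiplication by $\pm\nu$, which is acyclic. The composite of the connecting map $\Gamma[-2]\to\Gamma'$ with $\operatorname{Res}$ is therefore an isomorphism. ∎

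**4.4.2 Theorem.** *Let $A$ be a chart of finite type over a power series ring over a perfect field. Let $f\ne0$, and let $E$ be an overconvergent $F$-isocrystal on $(A,f)$. Then every $\Gamma(\Sigma)$ is finite. In particular $E$ is a coherent $\mathcal D^\dagger_{\mathcal X}$-module, and so are its local cohomology sheaves along any closed subset.*

*Proof.* We use induction on the largest $p$-rank of a component of $\Sigma$, for all $N$ at once, and then on the number of components of that $p$-rank. By (4.3.0.1) we may assume that $\Sigma$ is dense and open in an integral closed subscheme $Z$. For the same reason, finiteness for one dense open subset of $Z$ of the allowed form implies it for all of them. This remark applies equally to any integral subscheme with the same $p$-rank as $Z$.

In the local case blow up the ideal $(x)\mathcal O_Z$. By theorem 3.2.2 there is then a projective alteration $Y\to Z$ satisfying the hypotheses of 4.3.2. Using a Segre embedding, we may suppose that $Y\subset\mathbb P^{N'}_A$, and that $Y\to Z$ is generically induced by a coordinate projection $\mathbb A^{N'}\to\mathbb A^N$. By 4.3.2, finiteness holds for the dense open subsets of $Y$.

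Forget the extra coordinates one at a time. At each step the source is generically defined over its image by one monic polynomial. By 4.4.1 finiteness passes from the source to the image, and so finally to $Z$.

The last assertion is the case $N=0$. ∎

For constant $E$, this says that $\mathcal O(^\dagger T)_{\mathbb Q}$ is $\mathcal D^\dagger$-coherent for every divisor $T$, which is the question raised in [Ca].

### 4.5 De Rham cohomology.

For $0\ne f\in k[[x_1,\dots,x_n]]$ put
$$\mathcal R_f=\varinjlim_{\lambda\to1}\Gamma\big(\{|x_1|,\dots,|x_n|<1,\ |f|\ge\lambda\},\mathcal O\big).$$
For $n=1$ and $f=x_1$ this is the Robba ring.

**4.5.1 Theorem.** *For every overconvergent $F$-isocrystal $E$ on $(k[[x_1,\dots,x_n]],f)$, the de Rham cohomology groups of $E\otimes\mathcal R_f$ have finite dimension over $W(k)_{\mathbb Q}$.*

*Proof.* If $f$ is a unit, $E\otimes\mathcal R_f$ is trivial by 1.2.2. Otherwise, by 4.4.2, it suffices to show that
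$$H^i_{\rm dR}(E\otimes\mathcal R_f)\simeq\operatorname{Tor}^{D^\dagger}_{n-i}(\mathcal O_1,E).$$

For an LB space $V$, let $V^{\rm an}$ be the space of power series in new variables $X_1,\dots,X_n$ that have coefficients in one of its Banach spaces and converge for $|X|<1$. This functor is exact, by the remark in §4.1. If $V$ is a $D^\dagger$-module, let $C(V)$ be the Koszul complex of the $2n$ commuting operators $X_j-x_j$ and $\partial/\partial X_j+\partial_j$ on $V^{\rm an}$.

For $V=E$, use first the operators $X_j-x_j$. They form a regular sequence on the product of $X_\lambda$ with the open polydisk, which is an increasing union of affinoids with dense restriction maps. Their zero locus is $\{|x|<1,\ |f|\ge\lambda\}$. So $C(E)$ is, up to shift, quasi-isomorphic to the de Rham complex of $E\otimes\mathcal R_f$.

For $V=D^\dagger$ we have $V^{\rm an}=\mathcal A_{\mathbb Q}^{\rm an}\{\partial_1\}\cdots\{\partial_n\}$. Use first the operators $\partial/\partial X_j+\partial_j$. By 4.2.1, applied to the $-\partial/\partial X_j$, their Koszul complex resolves $\mathcal A^{\rm an}_{\mathbb Q}$. The Koszul complex of the $X_j-x_j$ on this ring resolves $\mathcal O_1$. Right multiplication by $D^\dagger$ induces the transposed action on $\mathcal O_1$.

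Finally, $E$ is coherent, so it has a resolution by finite free $D^\dagger$-modules. Applying $C$ to this resolution gives the required isomorphism. ∎
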